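\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\title{An $O(\sqrt{\log n})$-Approximate Nearest Neighbor Data Structure for the RMS Matching Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The RMS matching distance, or $2$-Wasserstein distance, compares two sets of $n$ points by the cheapest perfect matching between them under squared Euclidean costs. We study nearest neighbor search among $N$ such sets. For unsquared costs, logarithmic approximations have been known for over twenty years. They rely on tree embeddings, which break down for squared costs. Andoni, Naor and Neiman (ICALP 2016) pointed out that no non-trivial search algorithm was known for the RMS distance.

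We give such an algorithm. In any fixed dimension and for any $0<\rho\le1$, our data structure returns an $O(\sqrt{\log n}/\rho)$-approximate nearest neighbor with space $N^{1+\rho}$ and query time $N^{\rho}$, up to factors polynomial in the size of one point set. In arbitrary dimension, and for every fixed $p\ge 1$, we obtain an $O(\log^2 n/\rho^2)$-approximation for the $p$-Wasserstein distance.

We bundle edges by growing subcells, as Lahn and Raghvendra did to approximate a single RMS matching. A point set is encoded by the loads that a transport plan from a reference set places on the bundles. A convex surcharge on these loads makes the encoding a Lipschitz function of the point set. In three or more dimensions, its Lipschitz constant is optimal up to a constant factor.
\end{abstract}

\section{Introduction}
Let $A=\{x_1,\ldots,x_n\}$ and $B=\{y_1,\ldots,y_n\}$ be multisets of $n\ge2$ points in $\R^d$. We call them \emph{$n$-sets}, and we assume that all input coordinates are integers in $[0,\Delta]$. For $p\ge1$, the \emph{$p$-Wasserstein distance} between them is
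\[
W_p(A,B)=\min_{\sigma}\Big(\frac1n\sum_{i=1}^n\|x_i-y_{\sigma(i)}\|^p\Big)^{1/p},
\]
where $\sigma$ ranges over permutations and $\|\cdot\|$ is the Euclidean norm. The distance $W_1$ is the \emph{earth mover's distance}, and $W_2$ is the \emph{RMS distance}. Given a collection $\D$ of $N$ $n$-sets and a query $n$-set $Q$, a set $B\in\D$ is a \emph{$c$-approximate nearest neighbor} of $Q$ if $W_p(Q,B)\le c\,W_p(Q,B')$ for every $B'\in\D$. We wish to preprocess $\D$ so that such a set can be found without comparing $Q$ to most of $\D$.

This is the retrieval problem for images, shapes and documents that are stored as point clouds. In graphics and statistics, $W_2$ is often preferred to $W_1$. Faster algorithms for a single distance do not solve the retrieval problem, since a scan of $\D$ still takes $N$ distance computations.

\paragraph{Previous Results.}
For $W_1$ in fixed dimension, Charikar~\cite{charikar} and Indyk and Thaper~\cite{it} used randomly shifted quadtrees to embed point sets into $\ell_1$. Together with locality-sensitive hashing~\cite{him}, this gives a logarithmic approximation with sub-linear query time. In high dimensions, Andoni, Indyk and Krauthgamer~\cite{aik} obtained a polylogarithmic approximation. Jayaram, Waingarten and Zhang~\cite{jwz} improved it to $\log n\cdot\poly(\log\log n)$ by data-dependent hashing.

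Much less is known for $p>1$. Since $W_1\le W_2\le\sqrt n\,W_1$, the structures above apply to $W_2$ at the price of a factor $\sqrt n$. Linearized optimal transport embeds $W_2$ into Hilbert space, but the embedding is only H\"older continuous~\cite{mdc}. There are data structures for every normed space~\cite{annrw1,annrw2}, but $W_2$ is not induced by a norm. Andoni, Naor and Neiman~\cite{ann16,ann18} observed that no non-trivial algorithm was known for nearest neighbor search or sketching under $W_2$. They gave a partial explanation: the square root of every finite metric embeds almost isometrically into $W_2$ over $\R^3$. We are not aware of any earlier data structure for $W_2$, even in the plane, with approximation factor $n^{o(1)}$, space $\poly(N,n)$ and query time $N^{1-\Omega(1)}\poly(n)$.

\paragraph{Our Results:}
Our main theorem provides such a data structure.

\begin{theorem}\label{thm:main}
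Fix the dimension $d$, and let $0<\rho\le1$. A collection of $N$ $n$-sets can be preprocessed in $N^{1+\rho}\poly\{n,\log N,\log\Delta,1/\rho\}$ time and space so that the following holds. For every fixed query, an $O(\sqrt{\log n}/\rho)$-approximate nearest neighbor under $W_2$ is returned in $N^{\rho}\poly\{n,\log N,\log\Delta,1/\rho\}$ time, with probability at least $2/3$.
\end{theorem}

A variant of the construction handles every exponent and every dimension.

\begin{theorem}\label{thm:general}
Fix $p\ge1$. For arbitrary $d$, the statement of Theorem~\ref{thm:main} holds for $W_p$ with approximation factor $O(\min\{d,\log n\}\cdot\log n/\rho^2)$. The time and space bounds gain a factor polynomial in $d$.
\end{theorem}

Neither approximation factor depends on $N$ or $\Delta$. Independent repetition raises the success probability. We also show that the embedding behind Theorem~\ref{thm:main} is optimal for $d\ge3$ (Lemma~\ref{lem:lower}).

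\paragraph{Basics of Transport:}
A \emph{coupling} of two distributions is a joint distribution that has them as its marginals. Minimizing $(\E\|x-y\|^p)^{1/p}$ over couplings extends $W_p$ to a metric on finitely supported distributions. On $n$-sets, viewed as uniform distributions, it agrees with the definition above and can be computed by the Hungarian algorithm.

We work in the real RAM with floor and elementary functions, and with uniform and Gaussian random numbers. A point of a polytope is a \emph{$\tau$-minimizer} of a function if its value is within $\tau$ of the minimum. We use the following standard consequence of the ellipsoid method~\cite{gls}. Given a rational polytope and an efficiently computable convex function on it with Lipschitz constant $K$, a $\tau$-minimizer can be found in time polynomial in the size of the polytope's description and in $\log(K/\tau)$.

\section{Overview of our Approach}
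We combine an idea from geometric matching with an idea from data-dependent hashing. We summarize both before describing the construction.

\paragraph{Approximate RMS Matching:}
Lahn and Raghvendra~\cite{lr} approximate one RMS matching in the plane in $n^{5/4}\poly\{\log n,1/\varepsilon\}$ time. They divide each cell of a randomly shifted quadtree into subcells that grow in proportion to their distance from the cell's boundary. The subcells group the edges into bundles of nearly equal squared length, and matching edges in one bundle are treated as interchangeable. They also add a small surcharge to the edges. It hardly affects the optimum, but it limits how much the matching changes during the algorithm.

\paragraph{Hashing in Shrinking Balls:}
A search structure does not need one embedding of the whole space. Suppose that every ball of radius $R$ can be mapped into $\ell_1$ so that pairs at distance more than $R/2$ stay far apart and very close pairs stay close. Hashing the images splits the data in the ball into groups of half the radius, and each group can be embedded afresh around one of its own members. Recursions of this kind are used for $\ell_p$ spaces in~\cite{bg,kps}; see also~\cite{annrw2}. Our task is to find the map for a ball of $W_2$.

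\paragraph{Our Algorithm:}
Let $A$ be the center of the ball. Around every point of $A$ we place subcells that grow with the distance from that point. A transport plan from $A$ to a set $B$ then puts a load on each of $O(n\log n)$ bundles. If the plans for $B$ and $B'$ have nearly the same loads, then $B$ and $B'$ are close. The converse fails for optimal plans, since a tiny motion of $B$ can reroute the whole matching.

We restore the converse with two surcharges. The first is an entropy-like function of the loads. It changes the cost by only a constant factor, yet it is strongly convex in $\ell_1$ with modulus $\Omega(1/\log n)$. Moving $B$ by $r$ changes the cost of a plan by $O(r/R)$, so the loads of the best plan move by $O(\sqrt{(r/R)\log n})$. This would already give an $O(\log n)$-approximation.

The second surcharge is specific to squared distances. The cost of a plan interacts with the positions of the points of $B$ only through the mean location from which each point is served. We make the cost strongly convex in these means as well. This absorbs the first-order effect of moving $B$, and the loads then move by only $O((r/R)\sqrt{\log n})$.

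\paragraph{Comparison with~\cite{lr}:}
We take from~\cite{lr} the growing subcells that define the bundles. Both works also use a surcharge to control how a solution changes. Their surcharge is linear and bounds the length of augmenting paths. Ours is convex and bounds the sensitivity to the input. We do not use their primal-dual algorithm.

Several other ingredients have precedents. Encoding a distribution by its plan from a reference distribution is the idea of linearized optimal transport~\cite{wang,mdc}. Entropic regularization of plans is standard~\cite{cuturi}, as is the principle that strong convexity yields stability~\cite{be}. Our second surcharge is a barycentric transport cost in the sense of~\cite{grst}.

\paragraph{Extensions and Open Problems:}
Our hash functions depend on the data, so they do not give a worst-case sketch for $W_2$. That part of the question in~\cite{ann16} is not settled here. Lemma~\ref{lem:lower} limits embeddings of our type and is not a lower bound for all data structures. It also says nothing about the plane. We have not optimized the polynomial dependence on $n$.

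\paragraph{Organization:}
Section~\ref{sec:embed} defines the embedding and proves its two properties. Section~\ref{sec:ds} builds the data structure and proves Theorem~\ref{thm:main}. Section~\ref{sec:general} proves Theorem~\ref{thm:general}. Section~\ref{sec:proofs} contains two deferred proofs and the lower bound.

\section{Our Embedding}\label{sec:embed}
In this section $d$ is fixed and $W=W_2$. We are given a center $A=\{x_1,\ldots,x_n\}$ and radii $R\ge50r>0$. We rescale so that $R=1$, and we set
\[
\eta=1/50,\qquad \delta=r/R\le\eta .
\]
We will define a vector $f(B)$ for every $n$-set $B$ with $W(A,B)\le2$.

\subsection{Subcells and Bundles}
For $k=0,1,\ldots,\lceil\log_2(2\sqrt n)\rceil$, take the points of the lattice $(\eta2^k/\sqrt d)\,\mathbb{Z}^d$ that have norm at most $2^{k+1}$. Let $Z$ be the union of these sets, so that $|Z|=O(\log n)$. The points of $Z$ are the centers of our subcells. They have the following property.
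\begin{itemize}
\item[(Z)] For every $v$ with $\|v\|\le2\sqrt n$, there is a $z\in Z$ with $\|v-z\|\le\eta(1+\|v\|)$.
\end{itemize}
Indeed, let $k\ge0$ be smallest with $\|v\|\le2^k$, and round $v$ to the $k$-th lattice. The error is at most $\eta2^{k-1}\le\eta(1+\|v\|)$.

A \emph{bundle} is a pair $(i,z)\in[n]\times Z$. It stands for the edges from $x_i$ to the vicinity of $x_i+z$. There are $m=n|Z|$ bundles. A \emph{plan} is a distribution $\theta$ on triples $(i,z,j)\in[n]\times Z\times[n]$ under which $i$ and $j$ are each uniform. The plans form a polytope that does not depend on $B$. We write $\theta(i,z)$ for the total probability of the bundle $(i,z)$, and we define
\[
u_{i,z}(\theta)=\theta(i,z)\,\|z\|^2,\qquad b_j(\theta)=\E_\theta[\,x_i+z\mid j\,].
\]
We call $u(\theta)$ the \emph{load vector} and $b(\theta)=(b_1(\theta),\ldots,b_n(\theta))$ the \emph{means} of the plan. Both are linear in $\theta$, because each $j$ has probability $1/n$.

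\subsection{A Convex Surcharge}\label{sec:surcharge}
Let $\Lambda=\ln(1+40m)$, and define $\psi$ on $[0,\infty)$ by
\[
\psi(0)=0,\qquad \psi'(t)=\min\Big\{2,\ 1+\frac{\ln(1+mt)}{\Lambda}\Big\}.
\]
For a non-negative vector $u$ with finite support, let $\Psi(u)=\sum_\ell\psi(u_\ell)$. The following lemma holds for every integer $m\ge1$, and its proof is in Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:psi}
The function $\Psi$ is convex, and for non-negative vectors $u,u'$:
\begin{itemize}
\item[(i)] $\|u\|_1\le\Psi(u)\le2\|u\|_1$ and $|\Psi(u)-\Psi(u')|\le2\|u-u'\|_1$.
\item[(ii)] If $\|u\|_1,\|u'\|_1\le40$ and both vectors are supported on one set of $m$ coordinates, then
\[
\Psi(u)+\Psi(u')-2\Psi\Big(\frac{u+u'}2\Big)\ge\frac{\|u-u'\|_1^2}{324\Lambda}.
\]
\end{itemize}
\end{lemma}

\subsection{Cost of a Plan}
For sequences $v,v'$ of $n$ vectors, write $\langle v,v'\rangle_n=\frac1n\sum_j\langle v_j,v'_j\rangle$, and let $\|\cdot\|_n$ be the corresponding norm. Given $B$, list its points as $y=(y_1,\ldots,y_n)$. The \emph{cost} of a plan $\theta$ for $B$ is
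\begin{equation}\label{eq:cost}
J_B(\theta)=\E_\theta\|x_i+z-y_j\|^2+\|b(\theta)-y\|_n^2+\eta^2\,\Psi(u(\theta)).
\end{equation}
This is a convex function of $\theta$. We compute a $\delta^2$-minimizer $\theta_B$ of $J_B$ by a deterministic polynomial-time procedure, and we set
\[
f(B)=u(\theta_B).
\]
If we reorder the points of $B$ and permute the index $j$ of $\theta_B$ in the same way, the result is still a $\delta^2$-minimizer and has the same load vector. In the proofs we may therefore order $B$ as we like.

\begin{lemma}\label{lem:cheap}
If $W(A,B)\le2$, then $\E_{\theta_B}\|x_i+z-y_j\|^2\le37\eta^2$ and $\|f(B)\|_1\le37$.
\end{lemma}
\begin{proof}
Order $B$ so that an optimal matching pairs $x_j$ with $y_j$, and let $v_j=y_j-x_j$. Then $\|v\|_n\le2$, so each $\|v_j\|\le2\sqrt n$. Choose $z_j$ for $v_j$ by (Z). The triangle inequality for $\|\cdot\|_n$ gives $\|v-z\|_n\le3\eta$ and $\|z\|_n\le3$.

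Consider the plan that puts probability $1/n$ on each triple $(j,z_j,j)$. Each of the first two terms of \eqref{eq:cost} is at most $9\eta^2$. By Lemma~\ref{lem:psi}(i), the third is at most $18\eta^2$. Hence $J_B(\theta_B)\le36\eta^2+\delta^2\le37\eta^2$. All three terms are non-negative and $\|u\|_1\le\Psi(u)$, so both claims follow.
\end{proof}

\subsection{Separation and Stability}
We first show that distant sets receive distant vectors.

\begin{lemma}\label{lem:sep}
Let $W(A,B),W(A,B')\le2$. If $W(B,B')>1/2$, then $\|f(B)-f(B')\|_1\ge1/32$.
\end{lemma}
\begin{proof}
Write $\theta=\theta_B$ and $\theta'=\theta_{B'}$. Let $\alpha$ and $\alpha'$ be the distributions of $x_i+z$ under these two plans. By Lemma~\ref{lem:cheap}, both $W(\alpha,B)$ and $W(\alpha',B')$ are at most $\sqrt{37}\,\eta<1/8$. Hence $W(\alpha,\alpha')>1/4$.

We now couple $\alpha$ with $\alpha'$. In each bundle $(i,z)$, leave the mass $\min\{\theta(i,z),\theta'(i,z)\}$ in place. For each $i$, the two plans have equal amounts of mass left, since both give $i$ probability $1/n$. Couple these remainders arbitrarily. Moving from $x_i+z$ to $x_i+z'$ costs at most $2\|z\|^2+2\|z'\|^2$ per unit of mass. Therefore
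\[
\frac1{16}<W(\alpha,\alpha')^2\le2\sum_{i,z}|\theta(i,z)-\theta'(i,z)|\,\|z\|^2=2\|f(B)-f(B')\|_1.\qedhere
\]
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lem:stable}
Let $W(A,B),W(A,B')\le2$. If $W(B,B')\le\delta$, then $\|f(B)-f(B')\|_1\le1800\sqrt\Lambda\,\delta$.
\end{lemma}
\begin{proof}
Order the two sets so that $\|y-y'\|_n\le\delta$. Let $\theta=\theta_B$, $\theta'=\theta_{B'}$ and $\bar\theta=(\theta+\theta')/2$. Put
\[
g=\|b(\theta)-b(\theta')\|_n,\qquad S=\frac{g^2}{2}+\frac{\eta^2\|f(B)-f(B')\|_1^2}{324\Lambda}.
\]
The first term of \eqref{eq:cost} is linear in the plan. Apply the parallelogram law to the second term. Apply Lemma~\ref{lem:psi}(ii) to the third, which Lemma~\ref{lem:cheap} permits. This gives
\[
J_B(\theta)+J_B(\theta')-2J_B(\bar\theta)\ge S.
\]
Since $J_B(\bar\theta)\ge J_B(\theta)-\delta^2$, we obtain the first inequality below. The second follows in the same way from $J_{B'}$.
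\begin{equation}\label{eq:two}
J_B(\theta')-J_B(\theta)\ge S-2\delta^2,\qquad J_{B'}(\theta)-J_{B'}(\theta')\ge S-2\delta^2.
\end{equation}
Expanding the squares in \eqref{eq:cost} shows that every plan $\phi$ satisfies
\[
J_B(\phi)-J_{B'}(\phi)=-4\langle b(\phi),y-y'\rangle_n+2\|y\|_n^2-2\|y'\|_n^2 .
\]
So the left-hand sides in \eqref{eq:two} add up to $4\langle b(\theta)-b(\theta'),y-y'\rangle_n$, which is at most $4g\delta$. Thus $2S\le4g\delta+4\delta^2$, that is,
\[
\frac{2\eta^2\|f(B)-f(B')\|_1^2}{324\Lambda}\le(4g\delta-g^2)+4\delta^2\le8\delta^2 .
\]
Hence $\|f(B)-f(B')\|_1\le36\sqrt\Lambda\,\delta/\eta=1800\sqrt\Lambda\,\delta$.
\end{proof}

\section{Data Structure}\label{sec:ds}
The construction in this section serves both theorems, so $W$ now denotes any $W_p$. We first solve the problem for a single radius $r$. Let $c\ge50$ be a parameter, let $R_j=2^jcr$, and let $L\ge0$ be the smallest integer with $R_L\ge d\Delta$. Any two $n$-sets are within distance $R_L$.

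Suppose that for every $A\in\D$ and $1\le j\le L$ we have a map $f_{A,j}$, defined on the $n$-sets within distance $2R_j$ of $A$. Its values are non-negative vectors with polynomially many non-zero coordinates, and they are computable in polynomial time. Fix a query $Q$ and a set $B^*\in\D$ with $W(Q,B^*)\le r$. We require the following conditions, for some $0<\beta\le1$ and some numbers $s_j\ge0$.
\begin{itemize}
\item[(E1)] If $B,B'\in\D$ are within distance $R_j$ of $A$ and $W(B,B')>R_j/2$, then $\|f_{A,j}(B)-f_{A,j}(B')\|_1\ge\beta$.
\item[(E2)] If $W(A,B^*)\le R_j$, then $\|f_{A,j}(B^*)-f_{A,j}(Q)\|_1\le s_j$.
\item[(E3)] $\sum_{j=1}^Ls_j\le\rho\beta/12$.
\end{itemize}
If $N<\max\{3,L\}$, a scan of $\D$ meets our time bounds, so we assume otherwise. Let $k=\lceil5\ln N/\beta\rceil\le6\ln N/\beta$. The data structure consists of $\lceil6N^\rho\rceil$ independent trees.

\paragraph{Build:}
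Each node has a level $j$ and holds a subset of $\D$. The root has level $L$ and holds all of $\D$. A node picks one of its sets $A$ as its \emph{center} and discards every set that is farther than $R_j$ from $A$. Nodes of level $0$ are leaves.

At a node of level $j\ge1$, let $I$ be the set of coordinates on which $f_{A,j}(B)$ is non-zero for some set $B$ of the node. Draw $\omega^1,\ldots,\omega^k$ independently and uniformly from $[0,1)^I$. The \emph{key} of a vector $v$ is
\[
\big(\lfloor v_\ell+\omega^t_\ell\rfloor\big)_{\ell\in I,\ t\le k},
\]
and we store it as the list of its non-zero entries. Group the sets $B$ of the node by the key of $f_{A,j}(B)$. Each group becomes a child of level $j-1$. The children are kept in a search tree ordered by key.

\paragraph{Query:}
Start at the root of each tree. At a node of level $j\ge1$ with center $A$, stop if $W(A,Q)>2R_j$. Otherwise, move to the child that has the key of $f_{A,j}(Q)$, and stop if there is no such child. At a leaf, report the center. Finally, return the reported set that is closest to $Q$.

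\subsection{Analysis of the Data Structure}
Every set of $\D$ lies in at most one node on each level of a tree. So a tree is built with at most $NL$ evaluations of the maps and $N(L+1)$ distance computations. Searching it takes at most $L$ evaluations and $L+1$ distance computations. Keys and shifts add a factor polynomial in $k$ and in the number of non-zero coordinates.

\begin{lemma}\label{lem:tree}
If (E1)--(E3) hold, then with probability at least $0.9$ the query returns a set within distance $(c+1)r$ of $Q$.
\end{lemma}
\begin{proof}
Fix a tree. Call level $j$ \emph{good} if the search reaches a node of level $j$ that holds $B^*$ after the discarding step. Level $L$ is always good. Suppose that level $j\ge1$ is good, and let $A$ be the center of the node. Then $W(A,Q)\le R_j+r\le2R_j$, so the search continues.

For one shift $\omega^t$, two vectors $v,v'$ agree on all of $I$ with probability
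\[
\prod_{\ell\in I}\max\{0,1-|v_\ell-v'_\ell|\}.
\]
This product lies between $1-a$ and $e^{-a}$, where $a=\sum_{\ell\in I}|v_\ell-v'_\ell|$. By (E2), and because $s_j\le1/12$, the sets $Q$ and $B^*$ receive the same key with probability at least $(1-s_j)^k\ge e^{-2ks_j}$.

The vectors of the node's own sets are supported on $I$. By (E1), two of these sets at distance more than $R_{j-1}$ receive the same key with probability at most $e^{-k\beta}\le N^{-5}$. So with probability at least $1-N^{-3}$, every child has diameter at most $R_{j-1}$ and discards nothing.

By (E3), we have $\prod_je^{-2ks_j}\ge N^{-\rho}$. In particular, each factor is at least $1/N$. Given the past, level $j-1$ is therefore good with probability at least
\[
e^{-2ks_j}-N^{-3}\ge e^{-2ks_j}(1-N^{-2}).
\]
Since $L\le N$, level $0$ is good with probability at least $N^{-\rho}(1-N^{-2})^N\ge N^{-\rho}/2$. In that case the reported center is within $R_0=cr$ of $B^*$, and hence within $(c+1)r$ of $Q$. The probability that all trees fail is at most $e^{-3}<0.1$.
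\end{proof}

\paragraph{From one radius to all radii:}
Two distinct $n$-sets are at distance at least $1/n$. Let $r_0=1/(2(c+1)n)$. We build the structure for $r=r_0,2r_0,4r_0,\ldots$, up to the first radius that is at least $d\Delta$. A query searches all these structures and returns the closest set found.

Let $B^*$ be a nearest neighbor of $Q$, at distance $r^*$, and let $r$ be the smallest radius in the list with $r\ge r^*$. Only this radius needs to succeed. If $r^*>0$, then $r<2r^*$, and Lemma~\ref{lem:tree} gives a $2(c+1)$-approximation. If $r^*=0$, the returned set is within distance $1/(2n)$ of $Q$, so it equals $Q$. Both $L$ and the number of radii are $O(\log(cnd\Delta))$.

\subsection{Proof of Theorem~\ref{thm:main}}
Let $f_{A,j}$ be the map of Section~\ref{sec:embed} with center $A$ and radii $R_j$ and $r$. Lemma~\ref{lem:sep} gives (E1) with $\beta=1/32$. Lemma~\ref{lem:stable} gives (E2) with $s_j=1800\sqrt\Lambda/(2^jc)$. These numbers sum to at most $1800\sqrt\Lambda/c$. Since $\Lambda=O(\log n)$, condition (E3) holds for some $c=O(\sqrt{\log n}/\rho)$. Each evaluation of a map solves a convex program in $O(n^2\log n)$ variables. The theorem now follows from Lemma~\ref{lem:tree} and the discussion after it.\qed

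\section{Arbitrary Dimensions and Exponents}\label{sec:general}
The set $Z$ has size exponential in $d$. In this section we avoid listing the subcells. Instead, we use random partitions and consider only the subcells that contain input points. We fix $p\ge1$, write $W=W_p$, and set $\eta=1/80$. Constants may depend on $p$.

\subsection{Randomly Shifted Subcells}
We use the following standard random partitions. The proof is in Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:part}
For some $1\le\kappa=O(\min\{d,\log n\})$, there is a random map $P$ from $\R^d$ to integer vectors, which can be sampled and evaluated in polynomial time, such that for all $y,y'$:
\begin{itemize}
\item[(i)] $\Pr[P(y)\ne P(y')]\le\kappa\|y-y'\|$.
\item[(ii)] If $\|y-y'\|>1$, then $\Pr[P(y)=P(y')]\le1/(4n^3)$.
\end{itemize}
\end{lemma}

A \emph{bundling} $h$ consists of such a map $P$ and an independent uniform number $U\in[0,1)$. Consider an edge $(x,y)$ with $x\ne y$. Its \emph{rounded length} $t$ is the largest number of the form $2^{a+U}$, with $a\in\mathbb{Z}$, that is at most $\|x-y\|$. Thus $t\le\|x-y\|<2t$. The \emph{label} of the edge is $(t,P(y/(\eta t)))$. Edges of length zero have $t=0$ and a special label.

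We call $h$ \emph{faithful} for three $n$-sets $A,B,B'$ if the following holds for all $x\in A$, $y\in B$ and $y'\in B'$. Whenever $(x,y)$ and $(x,y')$ have the same label, with rounded length $t$, we have $\|y-y'\|\le\eta t$.

\begin{lemma}\label{lem:label}
(i) A random bundling is faithful for a fixed triple of $n$-sets with probability at least $3/4$.
(ii) Let $a=\max\{\|x-y\|,\|x-y'\|\}>0$. The edges $(x,y)$ and $(x,y')$ have different labels with probability at most $163\kappa\|y-y'\|/a$.
\end{lemma}
\begin{proof}
For (i), condition on $U$ and apply Lemma~\ref{lem:part}(ii) to each of the $n^3$ triples of points.

For (ii), we may assume that $\|y-y'\|<a/2$, since otherwise the bound exceeds $1$. The shorter edge then has length $a'\ge a-\|y-y'\|>a/2$. The rounded lengths differ with probability at most $\log_2(a/a')\le3\|y-y'\|/a$. If both equal $t$, then $t>a/2$. In this case $P$ separates the two points with probability at most $\kappa\|y-y'\|/(\eta t)\le160\kappa\|y-y'\|/a$.
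\end{proof}

Let $0<\zeta\le10^{-p}$ be a parameter. We draw $H=O(\zeta^{-1}\log(Nn))$ independent bundlings once, before building any tree. Fix the query $Q$, its nearest neighbor $B^*$, and an optimal matching between them. With probability at least $0.9$, both of the following hold.
\begin{itemize}
\item[(G1)] For all $A,B,B'\in\D$, at least half of the bundlings are faithful.
\item[(G2)] Let $x$ be a point of a set in $\D$, and let $(y,y')$ be a matched pair of $B^*$ and $Q$. The fraction of bundlings that give $(x,y)$ and $(x,y')$ different labels is at most $326\kappa\|y-y'\|/a+\zeta$, with $a>0$ as in Lemma~\ref{lem:label}.
\end{itemize}
Indeed, by Lemma~\ref{lem:label} and Chernoff bounds, each of the $N^3$ events in (G1) fails with probability at most $e^{-H/8}$. Each of the $Nn^2$ events in (G2) fails with probability at most $e^{-H\zeta/3}$. We assume (G1) and (G2) from now on.

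\subsection{The Embedding}
Fix a center $A=\{x_1,\ldots,x_n\}$ and a radius $R\ge50r$. We measure lengths, including rounded lengths, in units of $20R$. The map is to be defined for sets $B$ with $W(A,B)\le1/10$.

A plan is now a distribution $\pi$ on pairs $(i,j)\in[n]^2$ with uniform marginals. Under a bundling $h$, the bundle of the pair $(i,j)$ consists of the index $i$ and the label of $(x_i,y_j)$. The load of a bundle with rounded length $t$ is $t^p$ times its probability under $\pi$. Let $u^h_B(\pi)$ be the vector of loads. It is linear in $\pi$, and
\begin{equation}\label{eq:round}
2^{-p}\,\E_\pi\|x_i-y_j\|^p\le\|u^h_B(\pi)\|_1\le\E_\pi\|x_i-y_j\|^p .
\end{equation}
For fixed $h$ and $B$, all these vectors are supported on one set of $n^2$ coordinates. We therefore use $\Psi$ and $\Lambda$ from Section~\ref{sec:surcharge} with $m=n^2$. Define
\[
G_B(\pi)=\frac1H\sum_h\Psi\big(u^h_B(\pi)\big).
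\]
Let $\pi_B$ be a $\zeta$-minimizer of this convex function. Let $F_B(\pi)$ be the concatenation of the $H$ vectors $u^h_B(\pi)/H$, and set $f(B)=F_B(\pi_B)$. As before, we may order $B$ as we like.

Comparing $\pi_B$ with an optimal matching gives $G_B(\pi_B)\le2\cdot10^{-p}+\zeta\le3\cdot10^{-p}$. By \eqref{eq:round} and Lemma~\ref{lem:psi}(i),
\begin{equation}\label{eq:bounded}
\E_{\pi_B}\|x_i-y_j\|^p\le3\cdot5^{-p}\le(3/5)^p .
\end{equation}

\begin{lemma}\label{lem:sep2}
Condition (E1) holds with $\beta=320^{-p}/2$.
\end{lemma}
\begin{proof}
In our units, the hypothesis of (E1) reads $W(B,B')>1/40$. Let $h$ be faithful for $A,B,B'$, and write $u=u^h_B(\pi_B)$ and $u'=u^h_{B'}(\pi_{B'})$. We couple $B$ with $B'$.

In each bundle, pair up as much mass of $\pi_B$ and $\pi_{B'}$ as possible. Paired mass moves a distance of at most $\eta t$, so its total cost is at most $\eta^p\|u\|_1\le\eta^p$. For each $i$, the two remainders have equal mass, and we couple them arbitrarily. Pairing edges $(x_i,y)$ and $(x_i,y')$ of rounded lengths $t$ and $t'$ costs at most $(2t+2t')^p\le4^p(t^p+t'^p)$ per unit of mass. Hence
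\[
40^{-p}<W(B,B')^p\le80^{-p}+4^p\|u-u'\|_1,
\]
and so $\|u-u'\|_1\ge320^{-p}$. By (G1), this holds for at least half of the bundlings.
\end{proof}

\begin{lemma}\label{lem:stable2}
Suppose that $R\ge\kappa r$, $W(B^*,Q)\le r$ and $W(A,B^*)\le R$, in the original units. Then
\[
\|f(B^*)-f(Q)\|_1=O\big(\sqrt{(\kappa r/R+\zeta)\log n}\big).
\]
\end{lemma}
\begin{proof}
Write $B=B^*=\{y_j\}$ and $Q=\{y'_j\}$, ordered by the matching fixed above. Let $\delta_j=\|y_j-y'_j\|$ and $a_{ij}=\max\{\|x_i-y_j\|,\|x_i-y'_j\|\}$. Let $\pi$ be either $\pi_B$ or $\pi_Q$. The index $j$ is uniform under $\pi$, so $(\E_\pi\delta_j^p)^{1/p}\le r/(20R)$. Together with \eqref{eq:bounded}, this gives $\E_\pi a_{ij}^p\le1$.

If the edges $(x_i,y_j)$ and $(x_i,y'_j)$ have the same label under $h$, then the pair $(i,j)$ contributes equally to $u^h_B(\pi)$ and $u^h_Q(\pi)$. Otherwise, it adds at most $2\pi(i,j)a_{ij}^p$ to their $\ell_1$ distance. By (G2) and H\"older's inequality,
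\begin{equation}\label{eq:e}
\|F_B(\pi)-F_Q(\pi)\|_1\le652\kappa\,\E_\pi[\delta_ja_{ij}^{p-1}]+2\zeta\,\E_\pi a_{ij}^p\le\gamma,
\qquad\text{where } \gamma=33\kappa r/R+2\zeta .
\end{equation}
By Lemma~\ref{lem:psi}(i), it follows that $|G_B(\pi)-G_Q(\pi)|\le2\gamma$ for both plans. Therefore
\[
G_B(\pi_Q)\le G_Q(\pi_Q)+2\gamma\le G_Q(\pi_B)+\zeta+2\gamma\le G_B(\pi_B)+\zeta+4\gamma .
\]
Let $\bar\pi$ be the midpoint of the two plans. Since $G_B(\bar\pi)\ge G_B(\pi_B)-\zeta$, we get
\[
G_B(\pi_B)+G_B(\pi_Q)-2G_B(\bar\pi)\le4\gamma+3\zeta .
\]
All the load vectors involved have norm at most $1$. Apply Lemma~\ref{lem:psi}(ii) to each $h$, and then the Cauchy--Schwarz inequality to the average over $h$. This gives
\[
\|F_B(\pi_B)-F_B(\pi_Q)\|_1\le\sqrt{324\Lambda(4\gamma+3\zeta)} .
\]
Adding \eqref{eq:e} for $\pi=\pi_Q$ completes the proof, because $\gamma=O(1)$ and $\Lambda=O(\log n)$.
\end{proof}

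\subsection{Proof of Theorem~\ref{thm:general}}
Let $C$ be a sufficiently large constant, and put $c=C\kappa\log n/\rho^2$. Let $\bar L=O(\log(cnd\Delta))$ be a positive upper bound on $L$ over all radii, and put $\zeta=\rho^2/(C\bar L^2\log n)$. Lemma~\ref{lem:sep2} gives (E1). Lemma~\ref{lem:stable2} gives (E2), with
\[
\sum_js_j=O\Big(\sqrt{\kappa\log n/c}+\bar L\sqrt{\zeta\log n}\Big)=O(\rho/\sqrt C).
\]
So (E3) holds when $C$ is large enough. Each vector $f(B)$ has at most $n^2H$ non-zero coordinates and is computed in polynomial time. The trees are drawn independently of the bundlings, so Lemma~\ref{lem:tree} applies whenever (G1) and (G2) hold. The query succeeds with probability at least $0.9^2>2/3$.\qed

\section{Remaining Proofs}\label{sec:proofs}
\subsection{Proof of Lemma~\ref{lem:psi}}
The derivative $\psi'$ is non-decreasing and takes values in $[1,2]$. This gives convexity and (i). On $(0,40)$ we have $\psi''(t)=1/(\Lambda(t+1/m))$. So for $a,a'\in[0,40]$,
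\[
\psi(a)+\psi(a')-2\psi\Big(\frac{a+a'}2\Big)\ge\frac{(a-a')^2}{4\Lambda(a+a'+1/m)} .
\]
Sum this over the $m$ coordinates. Since $\sum_\ell(u_\ell+u'_\ell+1/m)\le81$, the Cauchy--Schwarz inequality gives (ii).\qed

\subsection{Proof of Lemma~\ref{lem:part}}
We use the better of two constructions. The first is a randomly shifted grid of side $1/\sqrt d$. Its cells have diameter $1$, and it separates $y$ from $y'$ with probability at most $\sqrt d\,\|y-y'\|_1\le d\|y-y'\|$.

The second is due to Datar et al.~\cite{diim}. Let $P(y)=(\lfloor\langle g_i,y\rangle+U_i\rfloor)_{i\le q}$, where the $g_i$ are independent standard Gaussian vectors and the $U_i$ are independent and uniform in $[0,1)$. One coordinate separates $y$ from $y'$ with probability at most $\E|\langle g_i,y-y'\rangle|\le\|y-y'\|$. If $\|y-y'\|>1$, then one coordinate agrees with probability at most $\Pr[|\langle g_i,y-y'\rangle|<1]<0.7$. So $\kappa=q=O(\log n)$ suffices.\qed

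\subsection{Optimality of the Embedding}
The map of Section~\ref{sec:embed} separates pairs at distance more than $R/2$ by a constant. It sends pairs at distance $r$ to vectors at distance $O(\sqrt{\log n})\cdot r/R$. We show that for $d\ge3$, no map into $\ell_1$ achieves a smaller factor. The construction is a polynomial-size instance of the one by Andoni, Naor and Neiman~\cite{ann16,ann18}.

\begin{lemma}\label{lem:lower}
For infinitely many $n$, there are radii $R,r$ with $R/r=\Theta(\sqrt{\log n})$ and a family of $n$-sets in $\R^3$ of $W_2$-diameter $R$ with the following property. If a map into $\ell_1$ sends all pairs at distance more than $R/2$ to vectors at distance at least $1$, then it sends some pair at distance $r$ to vectors at distance $\Omega(1)$.
\end{lemma}
\begin{proof}
Take a cubic expander on $M$ vertices whose diameter $D$ is at most $3\log_2M$. A random cubic graph has these properties with high probability. Note that $D=\Theta(\log M)$ and $D\le M$. Draw the graph in $\mathbb{Z}^3$, with each edge $e$ a lattice path of length $L_e=\poly(M)$, so that paths meet only at common endpoints. Place points along each edge $e$ with spacing $1/(ML_e)$, and let $S$ be the set of all these points. For a vertex $v$, let $B_v$ consist of $S$ and a second copy of $v$. Then $n=|S|+1$ satisfies $\log n=\Theta(\log M)$. A final rescaling makes the coordinates integers.

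We claim that $nW_2(B_u,B_v)^2=\mathrm{dist}(u,v)/M$, where $\mathrm{dist}$ is the graph distance. For the upper bound, shift the points along a shortest path from $u$ to $v$ by one position each. An edge $e$ contributes $ML_e^2$ steps of squared length $1/(ML_e)^2$, for a total of $1/M$.

For the lower bound, extend $\varphi=\mathrm{dist}(u,\cdot)$ linearly along each edge. We check that $|\varphi(z)-\varphi(z')|\le M\|z-z'\|^2$ for distinct $z,z'\in S$.
\begin{itemize}
\item Suppose that the points lie on one unit segment of an edge $e$. Then $\|z-z'\|\ge1/(ML_e)$, and $\varphi$ has slope at most $1/L_e$, which gives the bound.
\item Suppose that they lie on two unit segments with a common endpoint $w$. The segments are perpendicular or opposite, so $\|z-w\|^2+\|w-z'\|^2\le\|z-z'\|^2$. Apply the first case twice.
\item Otherwise, $\|z-z'\|\ge1$, while $|\varphi(z)-\varphi(z')|\le M$.
\end{itemize}
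The sums of $\varphi$ over $B_v$ and over $B_u$ differ by $\mathrm{dist}(u,v)$. Summing the inequality over any perfect matching therefore proves the claim.

Let $r=1/\sqrt{nM}$ and $R=r\sqrt D$. Adjacent vertices give sets at distance $r$. Vertices at graph distance more than $D/4$ give sets at distance more than $R/2$. Only $O(M^{7/4})$ pairs of vertices are within graph distance $D/4$, so the average distance between images is $\Omega(1)$. For any map of an expander into $\ell_1$, the average distance over all pairs is at most a constant times the average over edges~\cite{llr}. Hence some edge has images at distance $\Omega(1)$.
\end{proof}

\end{document}
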